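\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
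\newcommand{\fn}{\mathfrak n}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sK}{\mathsf K}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}

\title{Quantum cohomology of open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a commutative differential graded algebra to every simple normal crossings pair $(X|D)$, using genus zero Gromov--Witten invariants with tangency along $D$. Its cohomology is a version, in all degrees, of the quantum cohomology of a pair anticipated by Gross and Siebert. The invariants used are the naive ones, which differ from logarithmic invariants and change under blowups. We prove that a blowup with any normal crossings centre in $D$ preserves the algebra, up to quasi-isomorphism and an explicit bulk deformation. We deduce that every polarised smooth variety which is affine, or projective over an affine variety, has a quantum cohomology ring independent of the compactification used to define it. The main tool is a degeneration formula for quantum rings.
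\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent Let $X$ be a smooth complex projective variety, $D=D_1+\dots+D_k$ a simple normal crossings divisor, and $U=X\setminus D$. There are two standard ways to count rational curves with prescribed tangency along $D$. The \emph{logarithmic} theory treats all components of $D$ together. The \emph{naive} theory imposes tangency to each $D_i$ separately and multiplies the resulting classes. Nabijou and Ranganathan showed that the two differ, already for plane conics, and that blowups govern the difference~\cite{NR}; see also~\cite{BNR1,BNR2}.

The naive theory, in its root stack form, has an associative quantum product~\cite{FWY,TY}, but it changes when a stratum of $D$ is blown up. The logarithmic theory is invariant under such blowups~\cite{AW}. Gross and Siebert use it to construct the degree zero part of a ring, for log Calabi--Yau pairs among others~\cite{GS2}. Neither theory is an invariant of $U$, since two compactifications need not be related by blowups of strata.

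Symplectic geometry suggests that more is true. If $U$ is affine, its symplectic cohomology is a ring which depends only on $U$. Ganatra and Pomerleano~\cite{GP} construct a spectral sequence converging to it, with first page $\bigoplus_{s\in\NN^k}H^\star(S_s)$. Here $S_s$ is the product of the punctured normal bundles of the $D_i$ with $s_i\neq0$, over the interior of the stratum
\[
D_s=\bigcap_{s_i\neq 0}D_i .
\]
Gross and Siebert expect their ring to be the degree zero part of an algebro-geometric version of symplectic cohomology~\cite{GS1}. We construct a ring of this kind from Gromov--Witten theory, in all degrees, and prove that it is an invariant of $U$.

\subsection{The construction}
The naive quantum ring is spanned by classes $[\gamma]_s$, with $\gamma\in H^\star(D_s)$ and $s\in\ZZ^k$ a vector of contact orders. We enlarge it by allowing contact orders in $\ZZ\oplus\ZZ\omega$, where $\omega$ is infinitely large. The coefficients of $\omega$ give the enlarged ring $\sQ$ a $\ZZ^k$-grading, called the \emph{level}. The element $y_i=[1]_{\omega e_i}$ has infinite contact with $D_i$. Adjoin odd variables $\xi_i$ of level $e_i$ and set
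\begin{equation}\label{eq:K}
\sK(X|D,h)=\sQ[\xi_1,\dots,\xi_k]_{\text{level }0},\qquad d\xi_i=y_i .
\end{equation}
Here $h$ is a polarisation, and a curve class $\beta$ is weighted by $q^{h\cdot\beta}$. We call $\sK$ the \emph{quantum Gysin algebra}, because its classical limit in contact order zero is the Gysin complex computing $H^\star(U)$~\cite{Del,Mor}. Using the big quantum product at a \emph{bulk parameter} $t$ gives a deformation $\sK_t$.

The algebra has two gradings. The \emph{Koszul degree} counts the variables $\xi_i$, and the \emph{Hodge degree} of a class of type $(p,p')$ is $p-p'$.

\subsection{Results}
The first result shows that $\sK$ has the expected size. Put $H_{\log}=\bigoplus_{s\in\NN^k}\operatorname{gr}^W H^\star(S_s)$, where $W$ is the weight filtration.

\begin{customthm}{X}\label{thm:X}
For every pair $(X|D)$ and ample $h$, formula \eqref{eq:K} defines a commutative differential graded algebra over $\CC[[q]]$. As a complex it is homotopy equivalent to $H_{\log}[[q]]$, with a differential divisible by $q$. If $D$ is empty, it is the small quantum cohomology of $X$. If $K_X+D$ is trivial, it has a cohomological $\ZZ$-grading, and $H^0$ is the algebra of theta functions $\big(\bigoplus_{s\in\NN^k}H^0(D_s)\big)[[q]]$ with the naive quantum product.
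\end{customthm}

The second result concerns blowups whose centre need not be a stratum. It makes no positivity assumption.

\begin{customthm}{Y}\label{thm:Y}
Let $h$ be ample, and let $Z\subseteq D$ be a smooth connected subvariety having normal crossings with $D$. Let $\pi\colon X'\to X$ be its blowup, $E$ the exceptional divisor, and $D'$ the reduced preimage of $D$. For every bulk parameter $t$ there is a chain of quasi-isomorphisms of algebras
\[
\sK_t(X|D,h)\ \simeq\ \sK_{\pi^\star t+p}(X'|D',\pi^\star h).
\]
The correction $p$ is an explicit sum over trees. It is divisible by $q$ and has positive contact with $E$.
\end{customthm}

Now let $U$ be a smooth variety and $h\in\operatorname{Pic}(U)_\QQ$. Call a projective simple normal crossings compactification $(X|D)$ \emph{convex} if $h$ extends to an ample class and $\sum w_iD_i$ is nef for some integers $w_i>0$. One exists whenever $U$ is projective over an affine variety and $h$ is relatively ample. This includes every affine $U$ with arbitrary $h$. For a convex compactification we pass to the subalgebra of series in which $\sum w_is_i$ is bounded above. Its cohomology, tensored with the field $\Lambda$ of Puiseux series in $q$, is denoted $QH(U,h)$. The main theorem justifies this notation.

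\begin{customthm}{Z}\label{thm:Z}
Up to isomorphism, the $\Lambda$-algebra $QH(U,h)$, with its Koszul and Hodge gradings, depends only on $(U,h)$. It is independent of the convex compactification, of the extension of $h$, and of the weights $w_i$.
\end{customthm}

Thus the dependence of the naive theory on the birational model disappears in cohomology. In \S\ref{sec:examples} we compute the case of the affine quadric surface. We find the Betti numbers of the free loop space of $S^2$ when $h=0$, and zero otherwise, as Floer theory predicts.

\subsection{Earlier work}
The closest result is due to Budur~\cite{Bud}. For smooth \emph{affine} $U$ he constructs a Batalin--Vilkovisky algebra from the formal loop space of $U$. It is independent of the compactification and has a spectral sequence with the first page above. His construction does not use Gromov--Witten theory and carries no curve class parameters. Ours is given by curve counts, is defined for all pairs, and specialises to ordinary quantum cohomology.

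For a smooth divisor, under monotonicity hypotheses, Diogo and Lisi express the Floer differential through relative invariants~\cite{DL}. Johnston compares the degree zero rings of~\cite{TY} and~\cite{GS2}, and suggests that a logarithmic ring should exist in all degrees~\cite{Joh}. Herr, Holmes and Spelier prove splitting theorems for a logarithmic theory with negative contacts~\cite{HHS}.

Several ingredients are borrowed. The classes of \S\ref{sec:naive} are an elementary form of those in~\cite{NR,FWY,BNR2}, and Lemma~\ref{lem:universal} contains universal versions of Gathmann's recursion~\cite{Gat} and Li's degeneration formula~\cite{Li}. We prove what we need directly, so no comparison with root stacks is used. Infinite contact orders are a variant of You's mid-ages~\cite{You}. The degeneration argument is modelled on the weight complex of a semistable degeneration, and parallels Varolgunes's Mayer--Vietoris property~\cite{Var}.

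\subsection{Strategy and further questions}
We degenerate $X$ to the union of $X'$ and a projective bundle over $Z$. Theorem~\ref{thm:MV} expresses the quantum ring of $X$ as a fibre product of the rings of the two pieces, modulo a Gysin ideal. After passing to Koszul complexes the projective bundle contributes nothing, which gives Theorem~\ref{thm:Y}. To remove the correction $p$, we apply Theorem~\ref{thm:Y} to the trivial blowups $Z=D_i$. These act on bulk parameters by a $q$-adic contraction. Weak factorisation then gives Theorem~\ref{thm:Z}.

We do not prove a general comparison with Floer theory, and we do not show that the isomorphisms in Theorem~\ref{thm:Z} are canonical.

\begin{problem}[Comparison]
Identify $QH(U,h)$ with the symplectic cohomology of $U$ twisted by $h$, and for affine $U$ and $h=0$ with the algebra of~\cite{Bud}.
\end{problem}

\begin{problem}[Concave boundaries]
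Decide whether the correction $p$ can be removed when $D$ supports no nef divisor with positive coefficients.
\end{problem}

\subsection*{Conventions}
In a pair $(X|D)$ the $D_i$ are smooth, meet transversely, and may be empty or disconnected. For a compactification we take the irreducible components. We write $n=\dim X$, $c_1^{\log}=-K_X-D$ and $D\cdot\beta=(D_i\cdot\beta)_i$. Cohomology has complex coefficients and the Koszul sign rule is understood. Chow groups of stacks are those of~\cite{Kre}, with rational coefficients.

\section{Naive classes, combs, infinite contacts}\label{sec:naive}

\subsection{Setup: universal geometry}
Let $\fM$ be the stack of genus zero prestable curves $C$ with markings $x_1,\dots,x_m$, and let $\cA=[\Aff^1/\Gm]$. The stack $\fM(\cA)$ parametrises such curves with a line bundle $L$ and a section $\sigma$. We always restrict to an open substack of finite type which receives the stable maps under discussion. The degrees of $L$ on subcurves are then bounded.

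Let $\fV\subseteq\fM(\cA)$ be the closure of the locus where $C$ is smooth and the section is nowhere zero. Denote its universal pair by $(L_0,\sigma_0)$. Consider also curves with a line bundle $L$ and sections $\sigma$ of $L$ and $\sigma^-$ of $L^{-1}$. The product $\tau=\sigma\sigma^-$ is a constant. Let $\fW$ be the closure of the locus where $C$ is smooth and $\tau\neq0$.

Both stacks have toric charts. Fix $(C,L_0)$ of total degree zero. An edge $e$ of the dual tree cuts $C$ into a \emph{lower} half of degree $m_e\geq0$ and an \emph{upper} half of degree $-m_e$. Let $S$ be a smooth chart of $\fM$ at $C$, with smoothing parameters $z_e$. The upper half sweeps out a Cartier divisor $C_e^+$ in the universal curve, and $\mathcal O(\sum m_eC_e^+)$ extends $L_0$.

On a smooth fibre every section is a constant $\alpha$ times the canonical one. Near the smooth points of the component $v$ it is a unit times
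\[
\alpha_v=\alpha\prod_{e\,:\,v\text{ is in the upper half of }e}z_e^{m_e}.
\]
Near a node $e$ with lower vertex $v$, it is $\alpha_v$ times a local equation of $m_eC_e^+$. The section therefore extends exactly when all $\alpha_v$ are regular. So over $S$, the stack $\fV$ is the closure of the locus where all $z_e\neq0$ and
\begin{equation}\label{eq:chart}
\alpha_{v'}=\alpha_vz_e^{m_e}\qquad\text{for each edge $e$ with lower vertex $v$ and upper vertex $v'$.}
\end{equation}
Up to a smooth factor this is an affine toric variety, possibly not normal. Its cone consists of heights $\varphi_v\geq0$ and lengths $\ell_e\geq0$ with $\varphi_{v'}=\varphi_v+m_e\ell_e$. For $\fW$ we adjoin coordinates $\alpha_v^-$ with $\alpha_v\alpha_v^-=\tau$, and the cone acquires a coordinate $T$ with $\varphi_v\leq T$ for all $v$.

\subsection{Classes for one divisor}
Given $s\in\ZZ^m$, put $L=L_0(\sum s_jx_j)$ on $\fV$. The value $\alpha_j=\sigma_0(x_j)$ is a section of a line bundle with first Chern class $c_1(L|_{x_j})+s_j\psi_j$. By the charts, if $\alpha_j=0$ then $\sigma_0$ vanishes on the whole component containing $x_j$. Hence $\sigma_0$ defines a regular section $\sigma$ of $L$ on the reduced locus where $\alpha_j=0$ for all $j$ with $s_j<0$. Refined intersection gives a class
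\[
\fn_s=\Big(\prod_{s_j<0}\alpha_j^!\Big)[\fV]
\]
on the substack of $\fM(\cA)$ where $\sigma(x_j)=0$ whenever $s_j\neq0$.

When two curves are glued at markings with contact orders $b$ and $-b$, we write $\boxtimes$ for the pullback of the exterior product along a diagonal. It is the diagonal of $\cA$ if $b=0$, and of $B\Gm$ otherwise. Gluing maps are denoted $\gl$.

\begin{lemma}\label{lem:universal}
The following identities hold.
\begin{enumerate}
\item (Splitting) We have $\gl^!\fn_s=\fn_{(s',b)}\boxtimes\fn_{(s'',-b)}$. Here $s',s''$ are the contact orders on the two halves, and $b$ is determined by the degree of $L$ on either half.
\item (Combs) Suppose $s_j<0$. A \emph{comb} is a tree with a \emph{spine} vertex carrying $x_j$ and any number of \emph{teeth} $v$, each joined to the spine by an edge of weight $m_v>0$. Then
\[
\fn_s=\sum_{\text{combs}}\frac{\prod m_v}{|\Aut|}\,\gl_\star\Big(\big(\epsilon\cap[\sigma=0]\big)\boxtimes\prod_v\fn_{(s_v,m_v)}\Big),\qquad \epsilon=\prod_l\big(c_1(L|_{x_l})+s_l\psi_l\big).
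\]
Here $[\sigma=0]$ is the class of the Picard stack of the spine, and $l\neq j$ runs over the negative markings on the spine.
\item (Degeneration) The divisor of $\tau$ on $\fW$ is
\[
\sum\frac{\prod m_e}{|\Aut|}\,\gl_\star\big(\boxtimes_v\,\fn_{(m_e)_{e\ni v}}\big),
\]
summed over bipartite trees with weights $m_e>0$. The vertices of one colour use $(L,\sigma)$, the others use $(L^{-1},\sigma^-)$, and the markings have contact order zero.
\item (Forgetting) On the universal curve, $\fn_{(s,0)}$ is the flat pullback of $\fn_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Boundary divisors in the charts correspond to rays. The length of an edge with $m_e=0$ is a free parameter and gives one ray. All other lengths are determined by $\varphi$. Decomposing $\varphi$ into the components of its superlevel sets shows that, on the other rays for $\fV$, it is a multiple of the indicator function of a connected set of vertices. Contracting the edges of length zero leaves a comb. In the same way, the rays for $\fW$ with $T>0$ have $\varphi_v\in\{0,T\}$ and give bipartite trees.

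Use the chart at a general point of the divisor of a comb. The values on the teeth are units, and \eqref{eq:chart} says that the value on the spine is a unit times $z_e^{m_e}$ for each $e$. These equations define a scheme flat over the line of spine values, so they define the closure. The value on the spine therefore vanishes to order $\prod_em_e$, and $z_e$ vanishes to order $\prod_{e'\neq e}m_{e'}$. The same computation with $\tau$ in place of the spine value proves (3).

The first order of vanishing gives the comb formula for $\alpha_j^![\fV]$. Apply the remaining operators $\alpha_l^!$. On a tooth they produce $\fn_{(s_v,m_v)}$. On the spine the section $\alpha_l$ is identically zero, so the operator is a Chern class. This proves (2).

Since Gysin maps commute, it is enough to prove (1) before applying the $\alpha_j^!$ for the original markings. If $b>0$, the components of $z_e=0$ are the combs having the first half as a tooth. By the second order of vanishing, their multiplicities are those of the comb formula for the second half at the node. If $b=0$, then $z_e$ is a free coordinate and the evaluation maps $\fV\to\cA$ are flat. Both sides are then the class of the closure of the locus where $\sigma_0$ is nowhere zero.

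For (4), recall that the universal curve over $\fM$ is \'etale over the stack of $(m+1)$-pointed curves. When $x_{m+1}$ meets a node, or a marking with $s_j\geq0$, the value of $\sigma_0$ on the new component is a monomial in the existing coordinates. When it meets a marking with $s_j<0$, the new component is a lower vertex. Its value $\alpha_j'$ is a new coordinate subject to $\alpha_j=\alpha'_jz^{|s_j|}$, where $z$ is a local equation of $x_j$. So these equations cut out the new $\fV$ in a sum of line bundles over the universal curve of the old one. Intersecting first with $\alpha_j'=0$ turns them into $\alpha_j=0$, and (4) follows by commutativity of Gysin maps.
\end{proof}

\subsection{Infinite contact orders}
Order $\LL=\ZZ\oplus\ZZ\omega$ so that $\omega$ exceeds every integer. Let $s\in\LL^m$ have integer sum, and let $s(N)$ be its specialisation at $\omega=N$.

The class $\fn_{s(N)}$ is polynomial in $N$ for $N\gg0$. Indeed, if no entry is negative then all entries are finite. Otherwise apply Lemma~\ref{lem:universal}(2). The finite set of combs is independent of $N\gg0$, their weights are linear in $N$, and each tooth has fewer negative entries than $s$. The claim follows by induction.

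We define $\fn_s$ to be the constant term of this polynomial. Taking constant terms respects products, so the identities of Lemma~\ref{lem:universal} persist, with $\omega$ set to zero in numerical coefficients.

\subsection{Invariants}
A pair gives a smooth map $X\to\cA^k$ with relative tangent bundle $T_X(-\log D)$. The induced morphism
\[
\mu\colon\overline{\mathcal M}_{0,m}(X,\beta)\to\fM(\cA)\times_\fM\dots\times_\fM\fM(\cA)
\]
carries the usual perfect obstruction theory, and so a virtual pullback $\mu^!$~\cite{Man}. Let $s_1,\dots,s_m\in\LL^k$ have sum $D\cdot\beta$. Each divisor $D_i$ gives a vector of $m$ contact orders, and hence a class $\fn$. Multiply these $k$ classes over the smooth stack $\fM$ and apply $\mu^!$. The result is supported where each $x_j$ maps to $D_{s_j}$. It has dimension
\begin{equation}\label{eq:vdim}
n-3+m+c_1^{\log}\cdot\beta-\textstyle\sum_j\nu(s_j),
\end{equation}
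where $\nu(s)$ is the number of negative entries of $s$.

Integration defines invariants $\langle a_1,\dots,a_m\rangle_\beta$ of elements of
\[
\cH(X|D)=\bigoplus_{s\in\LL^k}H^\star(D_s).
\]
They are zero in the unstable range, and when the contact orders do not sum to $D\cdot\beta$. We call the summands \emph{sectors}. Poincar\'e duality on $D_s$ gives a pairing $(\ ,\ )$ between the sectors $s$ and $-s$. We put $\deg[\gamma]_s=\deg\gamma+2\nu(s)$, which lies between $0$ and $2n$.

Virtual pullback commutes with proper pushforward, flat pullback and Gysin maps~\cite{Man}, and the obstruction theories are compatible with cutting a node and forgetting a marking~\cite{Beh}. Hence Lemma~\ref{lem:universal}(1), applied to all $k$ factors, gives the splitting axiom. A node of contact order $s$ contributes the diagonal of $D_s$. The WDVV equations follow as usual. Lemma~\ref{lem:universal}(4) gives the unit, string and divisor equations for classes in sector zero.

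For three-pointed constant maps, $\fV$ is $\cA$ and each $\alpha_j$ is its coordinate. Thus, if $s_1+s_2+s_3=0$,
\begin{equation}\label{eq:classical}
\big\langle[\gamma_1]_{s_1},[\gamma_2]_{s_2},[\gamma_3]_{s_3}\big\rangle_0=\int_{\bigcap_{i\in J}D_i}\gamma_1\gamma_2\gamma_3\prod_{i\in J}D_i^{\nu_i-1}.
\end{equation}
Here $\nu_i$ counts the markings with negative contact along $D_i$, and $J=\{i:\nu_i>0\}$.

\section{The quantum Gysin algebra}\label{sec:algebra}

\subsection{Setup: polarisations, weights and bulk parameters}\label{sec:setup}
Polarisations are taken to be integral. For rational ones, replace $q$ by a root. We must allow some which are not ample.

\begin{definition}
A nef class $h$ is \emph{admissible} if it is ample, or if there is a curve class $f$ with the following two properties.
\begin{enumerate}
\item The effective classes of bounded $h$-degree lie in finitely many sets $\beta_0+\NN f$.
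\item Either $c_1^{\log}\cdot f>0$, or the $D_i$ with $D_i\cdot f\neq0$ have empty intersection.
\end{enumerate}
\end{definition}

Consider an operation built from the invariants and applied to fixed inputs. A term of total class $\beta$ lies in a sector of the form $s-D\cdot\beta$. By \eqref{eq:vdim} its degree is a constant minus $2c_1^{\log}\cdot\beta$. Degrees are bounded, and a sector with empty stratum is zero. So if $h$ is admissible, only finitely many $\beta$ of bounded $h$-degree contribute. This gives the $q$-adic convergence of the series below.

Fix $w\in\ZZ^k$ with $\sum w_iD_i$ nef. The choice $w=0$ is always allowed, and is the one meant in Theorems~\ref{thm:X} and~\ref{thm:Y}. Let $w(s)$ be the pairing of $w$ with the finite part of $s$. Let $F_N\cH$ be the sum of the sectors with $w(s)\leq N$. A \emph{bulk parameter} is an element $t\in qF_0\cH[[q]]$ of level zero and Hodge degree zero. Put
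\[
\dl a_1,\dots,a_m\dr_t=\sum_{\beta,l}\frac{q^{h\cdot\beta}}{l!}\langle a_1,\dots,a_m,t,\dots,t\rangle_\beta,\qquad (a\circ a',a'')=\dl a,a',a''\dr_t,
\]
with $l$ copies of $t$.

Let $\sQ$ be the direct sum over all levels of $\bigcup_NF_N\cH[[q]]$. It is a commutative, associative, unital algebra. Since $\sum w_iD_i$ is nef, the product respects the filtration $F$. Formula \eqref{eq:K} now defines a filtered commutative differential graded algebra $\sK_t$. A \emph{filtered quasi-isomorphism} is a map which is a quasi-isomorphism on every $F_N$.

\subsection{The classical limit and the small model}\label{sec:small}
The terms with $\beta=0$ and no bulk insertion define the classical complex. It is the sum over $s\in\ZZ^k$ of the complexes
\begin{equation}\label{eq:sector}
\bigoplus_{I\subseteq\{1,\dots,k\}}\xi_I\,H^\star(D_{s-\omega e_I}),\qquad \xi_I=\prod_{i\in I}\xi_i,\quad e_I=\sum_{i\in I}e_i .
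\end{equation}

\begin{lemma}\label{lem:classical}
The complex \eqref{eq:sector} is acyclic if $s$ has a negative entry. Otherwise its cohomology is $\operatorname{gr}^WH^\star(S_s)$, with $\operatorname{gr}^W_{i+l}H^i$ in Koszul degree $l$. This is compatible with restriction to a smooth subvariety transverse to the strata.
\end{lemma}

\begin{proof}
By \eqref{eq:classical}, the part of the differential which removes $\xi_i$ is the identity if $s_i<0$. It is the Gysin map if $s_i=0$, and multiplication by $D_i$ if $s_i>0$. This proves the first claim.

For $s\in\NN^k$, the variety $S_s$ is the complement of a simple normal crossings divisor in the normal bundle of $D_s$. The strata are vector bundles over the $D_{s-\omega e_I}$, and \eqref{eq:sector} is the first page of the Gysin spectral sequence. The strata have pure cohomology, so the later differentials vanish by weights~\cite{Del}.
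\end{proof}

Choose, for each $s$, a homogeneous contraction of \eqref{eq:sector} onto its cohomology. Write $\iota$, $\varpi$ and $\kappa$ for the inclusion, projection and homotopy. Let $\delta$ be the non-classical part of $d$. The series $\sum_l(\delta\kappa)^l$ converges on each element. Indeed, modulo a power of $q$ the number of bulk insertions is bounded and finitely many total classes occur, each with finitely many decompositions into nonzero effective classes.

The homological perturbation lemma gives a differential $d_t=\varpi\sum_l(\delta\kappa)^l\delta\iota$ on
\[
\sC=\textstyle\bigcup_NF_NH_{\log}[[q]],
\]
and inverse filtered homotopy equivalences $\iota_t\colon\sC\to\sK_t$ and $\varpi_t\colon\sK_t\to\sC$, given by similar series. The chain map $m_t(a,a')=\varpi_t(\iota_ta\cdot\iota_ta')$ induces the product on cohomology. We call $\sC_t=(\sC,d_t,m_t)$ the \emph{small model}. If all $w_i>0$, then each $F_N\sC$ is free of finite rank and $\sC=H_{\log}\otimes\CC[[q]]$.

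A volume form on $U$ gives an expression $K_X+D=\sum\lambda_iD_i$. Assign to $\xi_I[\gamma]_{s-\omega e_I}$ the \emph{cohomological degree}
\[
\deg[\gamma]_{s-\omega e_I}-|I|+2\textstyle\sum\lambda_is_i .
\]
If $t$ has cohomological degree two, then by \eqref{eq:vdim} the product has degree zero and $d$ has degree one.

\begin{proof}[Proof of Theorem~\ref{thm:X}]
For ample $h$ the perturbation $\delta$ is divisible by $q$, so the small model has the stated form. The case of empty $D$ is immediate. If all $\lambda_i=0$, there is nothing in negative degree, since $\nu(s-\omega e_I)\geq|I|$. Degree zero forces $I=\emptyset$, $s\in\NN^k$ and $\deg\gamma=0$, and all such elements are closed.
\end{proof}

\subsection{Changing the Koszul elements}
We will need some freedom in the choice of the $y_i$.

\begin{lemma}\label{lem:change-y}
Let $y_i'\in F_0\sQ$ have level $e_i$ and Hodge degree zero, with $y_i'\equiv y_i$ modulo $q$. Replacing $y_i$ by $y_i'$ in \eqref{eq:K} gives an isomorphic filtered differential graded algebra.
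\end{lemma}

\begin{proof}
We claim that multiplication by $y_i$ is bijective on each level whose $i$th entry is $-2$. It suffices to check this modulo $q$, where $t=0$. The three markings then have levels $1,1,-2$ along $D_i$. Apply the comb formula at the negative marking. A tooth has bounded degree, so it cannot carry either of the other two. The spine thus has the insertion $1$ and no descendants, and the unit equation leaves only the classical term. That term shifts the sector by $\omega e_i$, which proves the claim.

For $a$ of level $-e_I$, let $\tilde a$ be the element of level $-2e_I$ with $y_I\tilde a=a$. Define $\xi_I'a\mapsto\xi_Iy_I'\tilde a$. This is the identity modulo $q$, so it is bijective. It is multiplicative because $\widetilde{aa'}=\tilde a\tilde a'$ for disjoint index sets. It commutes with the differentials because $\widetilde{y_i'a}=y_i'y_i\tilde a$ for $i\in I$.
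\end{proof}

\section{Invariance I: degeneration and blowups}\label{sec:degeneration}

\subsection{Restriction to a boundary divisor}
Let $(Y|D+E)$ be a pair with a distinguished divisor $E$. In this subsection a subscript records only the contact order with $E$. Thus $[\gamma]_b$ has $\gamma\in\cH(E|D)$ if $b\neq0$, and $\gamma\in\cH(Y|D)$ if $b=0$. Let $\sA\subseteq\sQ$ be the subalgebra with finite contact along $E$, and write $\sA=\sA^{<0}\oplus\sA^0\oplus\sA^{>0}$ according to its sign.

Suppose that the bulk parameter has the form $t=\sum_{b\geq0}[t_b]_b$. For $b>0$ define $\nabla_b$ by $(\nabla_b,\gamma)=\dl[\gamma]_b\dr_t$, and put
\[
u(x)=t_0|_E+\sum_{b>0}t_bx^b+\sum_{b>0}b\,\nabla_b\,x^{-b}.
\]
Assume that $u$ is divisible by $q$ and that $h$ is admissible on $(E|D)$.

Let $\sR$ be formed like $\sQ$ from $\cH(E|D)[x^{\pm1}]$, where $x$ has weight $w_E$. Its product $*$ is the quantum product of $(E|D)$ at $u$, with a class $\beta$ weighted by $q^{h\cdot\beta}x^{-E\cdot\beta}$. Its pairing is the constant term in $x$, denoted $\CT$, of the pairing on $\cH(E|D)$. For $\eta=\sum\eta_bx^b$ and $l\neq0$ write $[\eta]_{l\omega}=\sum[\eta_b]_{l\omega+b}$. With $y=[1]_\omega$, define \emph{restriction} and \emph{Gysin} maps by
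\[
r\colon\sA\to\sR,\quad a\circ y=[r(a)]_\omega,\qquad\qquad g\colon\sR\to\sA,\quad g(\eta)=y\circ[\eta]_{-\omega}.
\]

\begin{proposition}\label{prop:restriction}
These maps have the following properties.
\begin{enumerate}
\item The map $r$ is a ring homomorphism, $g$ is its adjoint, and $a\circ[\eta]_{\pm\omega}=[r(a)*\eta]_{\pm\omega}$.
\item For $a\in\sA^0\oplus\sA^{>0}$ we have $r(a)=\partial_au$, the derivative of $u$ as a function of $t$.
\item We have $r(g(\eta))=\mathsf e*\eta$, where $\mathsf e=c_1(N_{E|Y})-x\,\partial_xu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider an invariant with exactly one marking of negative infinite contact along $E$. Apply the comb formula at this marking, and the splitting identity for the other divisors. As before, the markings of positive infinite contact lie on the spine. Each bulk insertion lies on the spine or on a tooth, and the sum over all teeth of weight $b$ is $b\nabla_b$. The contact orders on the spine sum to its degree against $E$. Hence, for $l_1,\dots,l_m>0$ with sum $l$,
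\begin{equation}\label{eq:spine}
\dl[\zeta_1]_{l_1\omega},\dots,[\zeta_m]_{l_m\omega},[\eta]_{-l\omega}\dr_t=\CT\dl\zeta_1,\dots,\zeta_m,\eta\dr^E_u .
\end{equation}
An extra insertion $a\in\sA^0\oplus\sA^{>0}$ on the left adds the insertion $\partial_au$ on the right. An extra insertion $a=[\gamma]_{-b}$ with $b>0$ adds
\begin{equation}\label{eq:negative}
(c_1(N_{E|Y})-b\psi)\gamma\,x^{-b}+\sum_{b'>0}b'\,\partial_a\nabla_{b'}\,x^{-b'}.
\end{equation}

Both $(r(a),\eta)$ and $(a,g(\eta))$ equal $\dl a,y,[\eta]_{-\omega}\dr_t$. This proves adjointness, and (2) follows from \eqref{eq:spine} and the unit equation. By \eqref{eq:spine} we also have $[\zeta]_\omega\circ[\zeta']_\omega=[\zeta*\zeta']_{2\omega}$. Evaluating $a\circ[\zeta]_\omega\circ y$ in two ways gives $a\circ[\zeta]_\omega=[r(a)*\zeta]_\omega$. So $r$ is a ring homomorphism. Dualising gives the formula for $-\omega$, and also
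\[
[\zeta]_\omega\circ[\eta]_{-\omega}=g(\zeta*\eta).
\]

Multiplying this last identity by $y$ shows that $rg$ is $\sR$-linear. For (3) it remains to compute $rg(1)$. We first find $g(1)$ from $(g(1),a)=(1,r(a))$. By (2), this number is zero for $a\in\sA^{>0}$, and is $(1,\gamma|_E)$ for $a=[\gamma]_0$. For $a=[\gamma]_{-b}$, insert \eqref{eq:negative} into $\dl\,\cdot\,,1,1\dr^E_u$. The terms without $\psi$ have no constant term in $x$, and the string equation gives $\dl\psi\gamma,1,1\dr^E_u=(\gamma,u)$. The result is $-b(\gamma,t_b)$. Therefore
\[
g(1)=[E]_0-\sum_{b>0}b\,[t_b]_b .
\]
By the divisor equation, differentiating in this direction multiplies a term of $\nabla_b$ by $E\cdot\beta$ minus the total contact of its bulk insertions. That factor is $b$. Now (2) gives $rg(1)=\mathsf e$.
\end{proof}

\subsection{Degeneration to the normal cone}\label{sec:cone}
Let $h$, $Z$ and $t$ be as in Theorem~\ref{thm:Y}, and let $w$ be any weight as in \S\ref{sec:setup}. Say that $Z$ has codimension $c$ and lies in exactly $D_1,\dots,D_j$, so $1\leq j\leq c$. We allow $c=1$.

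The special fibre of $\mathcal X=\operatorname{Bl}_{Z\times0}(X\times\Aff^1)$ is $Y_1\cup_EY_2$, where $Y_1=X'$ and $Y_2=\PP(N_{Z|X}\oplus\mathcal O)$. We write $D_i$ also for the strict transform of $D_i\times\Aff^1$ and for its restrictions. Pull back $h$ and the nef divisor $\sum w_iD_i$. This gives $E$ the weight $w_E=w_1+\dots+w_j$ on $Y_1$, and $-w_E$ on $Y_2$.

Let $f$ be the class of a line in a fibre over $Z$. On each of $(Y_1|D+E)$, $(Y_2|D+E)$ and $(E|D)$, either $h$ is ample or $c_1^{\log}\cdot f=c-j$. If $c=j$, then $D_1\cap\dots\cap D_j\cap E$ is empty. So $h$ is admissible on all three pairs.

\begin{lemma}\label{lem:vanishing}
Let $h\cdot\beta=0$. On $Y_1$, an invariant of class $\beta$ vanishes if its contact orders with $E$ are non-negative and not all zero. On $Y_2$, the invariants $\langle[\gamma]_b\rangle_\beta$ and $\langle y_i,[\gamma]_b\rangle_\beta$ vanish for $b>0$.
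\end{lemma}

\begin{proof}
On $Y_1$ we have $E\cdot\beta\leq0$. On $Y_2$ we must have $\beta=bf$, so the last marking has nonzero contact with $D_1,\dots,D_j$ and $E$. Its stratum has dimension at most $n-2$, and is empty if $c=j$. If $c>j$, the dimension \eqref{eq:vdim} is $n-2+b(c-j)>n-2$ in both cases.
\end{proof}

The divisors $D_i$, $Y_1$ and $Y_2$ give a smooth map $\mathcal X\to\cA^k\times[\Aff^2/\Gm]$, where $\Gm$ acts with weights $(1,-1)$. Multiply $[\fW]$ by the $k$ classes $\fn$ and take the virtual pullback to the space of stable maps to $\mathcal X$, which is proper over $\Aff^1$. Now compare the fibres $\tau=1$ and $\tau=0$, using parts (1) and (3) of Lemma~\ref{lem:universal}.

We obtain the degeneration formula. An invariant of $(X|D)$ is a sum over bipartite trees, weighted by $1/|\Aut|$. The vertices carry invariants of the pairs $(Y_i|D+E)$. An edge of weight $b>0$ has contact $b$ with $E$ on both sides, and contributes $b$ times the inverse of the pairing on $\cH(E|D)$. An insertion $a$ is replaced by its pullback $a|_{Y_i}$, with contact zero along $E$.

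The sums over all branches that can be attached to a vertex solve the equations
\begin{equation}\label{eq:trees}
t^{(1)}=t|_{Y_1}+\sum_{b>0}b\,\big[\nabla^{(2)}_b\big]_b,\qquad t^{(2)}=t|_{Y_2}+\sum_{b>0}b\,\big[\nabla_b^{(1)}\big]_b,
\end{equation}
where $\nabla_b^{(i)}$ is computed on $Y_i$ at $t^{(i)}$. By Lemma~\ref{lem:vanishing}, iteration converges to a unique solution in bulk parameters. We define $p=t^{(1)}-t|_{Y_1}$.

Differentiating \eqref{eq:trees} amounts to adding one marking to the branches, and makes sense in any direction $a\in\sQ(X|D)$. Put $\Phi_i(a)=\partial_at^{(i)}$. In a tree with three markings, the paths between them meet at a unique vertex. Summing according to this vertex gives
\begin{equation}\label{eq:cubic}
\dl a,a',a''\dr^X_t=\sum_{i=1,2}\dl\Phi_ia,\Phi_ia',\Phi_ia''\dr^{Y_i}_{t^{(i)}}.
\end{equation}

\subsection{A degeneration formula for rings}
Apply Proposition~\ref{prop:restriction} to $Y_1$ with the variable $x$, and to $Y_2$ with the variable $x^{-1}$. Equations \eqref{eq:trees} say exactly that the two series $u$ coincide. They are divisible by $q$. The two normal bundles of $E$ are dual. So both sides have the same filtered ring $\sR$, and $\mathsf e_1=-\mathsf e_2$. Define
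\[
\sB=\{(a_1,a_2)\in\sA_1\times\sA_2: r_1(a_1)=r_2(a_2)\},\qquad G(\eta)=(g_1(\eta),-g_2(\eta)).
\]
By Proposition~\ref{prop:restriction}, $G$ maps $\sR$ onto an ideal of $\sB$, and $\Phi=(\Phi_1,\Phi_2)$ takes values in $\sB$.

\begin{theorem}\label{thm:MV}
There are sequences, exact on every $F_N$,
\[
0\to\sB\to\sA_1\oplus\sA_2\xrightarrow{r_1-r_2}\sR\to0,\qquad\quad 0\to\sR\xrightarrow{G}\sB\xrightarrow{\rho}\sQ(X|D)\to0,
\]
where $\rho$ is a ring homomorphism and $\rho\Phi$ is the identity.
\end{theorem}

\begin{proof}
Let $\sR'\subseteq\sR$ consist of the series with no constant term in $x$. For $b>0$, Proposition~\ref{prop:restriction}(2) and Lemma~\ref{lem:vanishing} give
\[
r_1[\gamma]_b=\gamma x^b+q\cdot(\text{negative powers of }x),\qquad r_2[\gamma]_b=\gamma x^{-b}+(\text{positive powers of }x).
\]
Thus the map
\begin{equation}\label{eq:triangular}
r_1-r_2\colon\sA_1^{>0}\oplus\sA_2^{>0}\to\sR'
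\end{equation}
is block triangular modulo $q$, with invertible diagonal blocks. It is therefore a filtered isomorphism. The component $\sR'\to\sA_1^{<0}\oplus\sA_2^{<0}$ of $G$ is its adjoint, and is a filtered isomorphism for the same reason.

The constant term of $r_i[\gamma]_0$ is $\gamma|_E$. By adjointness, if $\eta$ is independent of $x$ then $G(\eta)$ has no negative part, and its contact zero part is $(i_{1\star}\eta,-i_{2\star}\eta)$. Here $i_1,i_2$ are the inclusions of $E$.

We need two facts about ordinary cohomology. First, the restriction $\cH(Y_2|D)\to\cH(E|D)$ is surjective. Second, a pair in $\cH(Y_1|D)\oplus\cH(Y_2|D)$ with equal restrictions to $E$ is uniquely of the form
\begin{equation}\label{eq:topology}
(a|_{Y_1},a|_{Y_2})+(i_{1\star}\eta,-i_{2\star}\eta).
\end{equation}
Each stratum of $\mathcal X$ is the degeneration of $D_s$ to the normal cone of $Z\cap D_s$. Both facts therefore follow, sector by sector, from the blowup and projective bundle formulas.

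The first fact and \eqref{eq:triangular} show that $r_1-r_2$ is surjective. Next take an element of $\sB$. Subtract the unique element of $G(\sR')$ with the same negative part. The contact zero part of the remainder has the form \eqref{eq:topology}, so subtract $\Phi(a)+G(\eta)$. What is left lies in the kernel of \eqref{eq:triangular} and hence is zero. Thus $\Phi\oplus G\colon\sQ(X|D)\oplus\sR\to\sB$ is a filtered isomorphism. Let $\rho$ be the projection to the first summand.

Give $\sB$ the sum of the pairings on the $\sA_i$. By adjointness $G(\sR)$ pairs trivially with $\sB$. Since $\Phi(a)$ has no negative part, only contact zero terms contribute to $(\Phi a,\Phi a')$, and so $(\Phi a,\Phi a')=(a,a')$. Together with \eqref{eq:cubic}, this gives
\[
\big(\rho(\Phi a\circ\Phi a'),a''\big)=(\Phi a\circ\Phi a',\Phi a'')=(a\circ a',a'').
\]
As $G(\sR)$ is an ideal, $\rho$ is a ring homomorphism.
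\end{proof}

\subsection{The projective bundle}
For a level-graded $\sB$-module $M$, let $\Kos(M)$ be the level zero part of $M[\xi_1,\dots,\xi_k]$, with $d\xi_i=\Phi(y_i)$. This functor is exact. It extends to bounded complexes and preserves filtered quasi-isomorphisms. By Lemma~\ref{lem:vanishing},
\begin{equation}\label{eq:Phi-y}
\Phi(y_i)\equiv(y_i,y_i)\pmod q .
\end{equation}

\begin{proposition}\label{prop:local}
The map $r_2\colon\Kos(\sA_2)\to\Kos(\sR)$ is a filtered quasi-isomorphism.
\end{proposition}

\begin{proof}
Each $F_N$ has the form $V[[q]]$, so we may work modulo $q$. Then the bulk parameter vanishes, the Koszul elements are the $y_i$, and only multiples of $f$ contribute. All maps preserve $w(s)$ exactly, so we may ignore the filtration.

Put $v=e_1+\dots+e_j$. A term of class $lf$ shifts the sector by $-l(v+e_E)$ and lowers the degree by $2l(c-j)$. We will repeatedly use that a sector with a negative entry has no classes of degree at most zero.

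The stratum $D_v\subseteq Y_2$ is a $\PP^{c-j}$-bundle over $Z$. Let $\gamma\in H^{2(c-j)}(D_v)$ be the class of its zero section, and let $\vartheta_E=[1]_{e_E}$. We claim that
\begin{equation}\label{eq:unit}
[\gamma]_v\circ\vartheta_E=1 .
\end{equation}
The classical term vanishes because the zero section misses $E$. The terms with $l\geq2$ vanish by degree. The term with $l=1$ is the scalar $\langle[\gamma]_v,\vartheta_E,[\pt]_0\rangle_f$. The only stable map meeting these constraints is the line joining a general point to the zero section. It is unobstructed, lies in no boundary divisor, and is cut out transversely. This proves \eqref{eq:unit}.

\emph{The case $c>j$.} The class $D_1$ generates $H^\star(D_v)$ over $H^\star(Z)$. Write $\gamma=D_1\gamma'+z$, with $z\in H^{2(c-j)}(Z)$. Then
\[
d\big(\xi_1[\gamma']_{v-\omega e_1}\big)=[D_1\gamma']_v=[\gamma]_v-[z]_v,
\]
because a term with $l\geq1$ has degree at most zero and negative contact with $E$. Fibre classes are contracted in $Z$, so the product is $H^\star(Z)$-linear and $[z]_v$ is nilpotent. By \eqref{eq:unit} the displayed boundary is invertible. Hence the unit is exact in $\Kos(\sA_2)$, and so also in $\Kos(\sR)$. Both algebras are acyclic.

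\emph{The case $c=j$.} Now $\gamma=1$. Put $\vartheta_i=[1]_{e_i}$. The same degree argument gives $[1]_v=\vartheta_1\circ\dots\circ\vartheta_j$. So $\vartheta_1,\dots,\vartheta_j,\vartheta_E$ are invertible cycles in $\Kos(\sA_2)$.

The finite parts of the contact orders with $D_1,\dots,D_j,E$ grade the cone of $r_2$ by the group $\ZZ^{j+1}/\ZZ(v+e_E)$. The invertible cycles act on this cone and permute its graded pieces transitively. It therefore suffices to treat the piece indexed by zero.

Since $D_1\cap\dots\cap D_j\cap E$ is empty, these $j+1$ finite contact orders all vanish in that piece. No term with $l>0$ can then contribute, and $r_2$ is classical restriction. By Lemma~\ref{lem:classical}, it induces the restriction from the spaces $S_s$ of $(Y_2|D)$ to those of $(E|D)$, for $s_1=\dots=s_j=0$. Projection from the zero section makes $Y_2\setminus(D_1\cup\dots\cup D_j)$ a line bundle over its intersection with $E$, compatibly with the other divisors. So these restrictions are isomorphisms on cohomology.
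\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Y}]
Let $\xi_E$ be an odd variable. Form
\[
\widetilde\sB=\sB\oplus\xi_E\sR,\quad d(\xi_E\eta)=G(\eta),\qquad\qquad \widetilde\sA_1=\sA_1\oplus\xi_E\sR,\quad d(\xi_E\eta)=g_1(\eta).
\]
By Proposition~\ref{prop:restriction} these are commutative differential graded algebras. We have homomorphisms
\[
\sK_t(X|D,h)=\Kos(\sQ(X|D))\longleftarrow\Kos(\widetilde\sB)\longrightarrow\Kos(\widetilde\sA_1).
\]
The left arrow is a filtered quasi-isomorphism by the second sequence of Theorem~\ref{thm:MV}. The first sequence and Proposition~\ref{prop:local} show that $\Kos(\sB)\to\Kos(\sA_1)$ is a filtered quasi-isomorphism. The right arrow extends this map and is the identity on the quotient $\xi_E\Kos(\sR)$, so it is one too.

Identify $\eta$ with $[\eta]_{-\omega}$. Then $\Kos(\widetilde\sA_1)$ is the algebra \eqref{eq:K} for $(X'|D')$ at $t^{(1)}=\pi^\star t+p$, except that $y_i$ is replaced by $\Phi_1(y_i)$. We conclude by \eqref{eq:Phi-y} and Lemma~\ref{lem:change-y}.
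\end{proof}

The proof gives filtered quasi-isomorphisms for every $w$. They preserve the Koszul and Hodge degrees.

\section{Invariance II: removing the bulk parameter}\label{sec:bulk}

\noindent From now on all weights $w_i$ are positive.

\subsection{Changing the polarisation}
Let $h$ and $h'=h+\sum\varepsilon_iD_i$ be admissible, with $\varepsilon_i\in\QQ$. Let $\Theta$ be the operator which multiplies the complex \eqref{eq:sector} by $q^{-\sum\varepsilon_is_i}$.

\begin{lemma}\label{lem:polarisation}
Let $w,w'$ be positive weights giving nef divisors. Suppose that $t$ is a bulk parameter for $w$ and $\Theta t$ is one for $w'$. Then the algebras
\[
H(\sK_t(X|D,h))\otimes\Lambda\qquad\text{and}\qquad H(\sK_{\Theta t}(X|D,h'))\otimes\Lambda,
\]
formed using $w$ and $w'$ respectively, are isomorphic.
\end{lemma}

\begin{proof}
Use the same contraction for both small models. Over $\Lambda$ both have underlying space $H_{\log}\otimes\Lambda$, and the series for $d_t$ and $m_t$ do not involve the weights. In a term of total class $\beta$, the output sector is the sum of the input and bulk sectors minus $D\cdot\beta$. So $\Theta$ carries the series for $(h,t)$ to those for $(h',\Theta t)$, term by term.
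\end{proof}

\subsection{A contraction on bulk parameters}

\begin{proposition}\label{prop:gauge}
Let $h$ be ample, and let $t$ be a bulk parameter with no component in sector zero. Then $H(\sK_t)\cong H(\sK_0)$ as bigraded $\CC[[q]]$-algebras.
\end{proposition}

\begin{proof}
Call two small models \emph{equivalent} if there is a bigraded filtered isomorphism of complexes between them which is multiplicative up to filtered homotopy. A chain of filtered quasi-isomorphisms of algebras from $\sK_t$ to $\sK_{t'}$ gives an equivalence $\sC_t\simeq\sC_{t'}$. Indeed, $\sC_t$ and $\sC_t\otimes\sC_t$ are bounded complexes of filtered free modules. Maps out of them therefore lift along filtered quasi-isomorphisms, uniquely up to homotopy. The resulting map $\sC_t\to\sC_{t'}$ is an isomorphism, because each $F_N\sC$ is finite free with differential divisible by $q$.

\emph{Step 1: the contraction.} Let $\mathcal T$ be the set of bulk parameters with no component in sector zero. A sector $s$ occurring in such a parameter has $s\neq0$ and $w(s)\leq0$. It therefore has a negative entry.

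Apply \S\ref{sec:degeneration} with $Z=D_i$. Then $X'=X$, the strict transform of $D_i$ is empty, and $E$ takes its place with the same weight. We obtain a map
\[
\Psi_i\colon\mathcal T\to\mathcal T,\qquad t\mapsto t^{(1)},
\]
with $\sC_t\simeq\sC_{\Psi_i(t)}$. It is a power series in $t$ over $\CC[[q]]$. So if $t\equiv t'$ modulo $q^N$, then
\[
\Psi_i(t)-\Psi_i(t')\equiv L_i(t-t')\pmod{q^{N+1}},
\]
where $L_i$ is the reduction of $\Phi_1$ modulo $q$.

We claim that $L_i$ preserves each sector and kills those with $s_i<0$. Let $a$ lie in sector $s$. The term $a|_{Y_1}$ is $a$ if $s_i=0$, and zero otherwise. The remaining terms of $L_i(a)$ come from the invariants $\langle a|_{Y_2},[\gamma]_b\rangle_{bf}$ with $b>0$. On $Y_2$ the divisors $D_i$ and $E$ are disjoint, so the second marking has no contact with $D_i$. This forces $s_i=b$. The other divisors have degree zero on $f$, and the claim follows.

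Hence $L_k\cdots L_1$ kills every sector occurring in $\mathcal T$. For $\Psi=\Psi_k\cdots\Psi_1$ we obtain $\Psi^N(t)\equiv\Psi^N(0)$ modulo $q^N$. Therefore
\[
\sC_t\simeq\sC_{\Psi^N(t)}\equiv\sC_{\Psi^N(0)}\simeq\sC_0\pmod{q^N}
\]
for every $N$.

\emph{Step 2: passage to the limit.} Let $I_N$ be the set of bigraded filtered automorphisms $\phi$ of the module $F_N\sC/q^N$ such that $\phi d_t=d_0\phi$, and such that $\phi m_t-m_0(\phi\otimes\phi)$ is filtered null-homotopic on $F_N(\sC\otimes\sC)/q^N$. By Step 1 it is nonempty.

The corresponding set for $t=0$ is a constructible subgroup of a complex algebraic group, hence is closed, and $I_N$ is one of its cosets. The images in $I_N$ of the sets $I_{N'}$ with $N'\geq N$ thus form a descending chain of nonempty closed sets. This chain stabilises. By the Mittag-Leffler condition, $\varprojlim I_N$ is nonempty.

An element of the limit is an isomorphism of complexes $\phi\colon\sC_t\to\sC_0$. Let $a,a'$ be cycles with $a\otimes a'\in F_M$. For every $N$, the element $\phi m_t(a,a')-m_0(\phi a,\phi a')$ lies in $d_0F_M\sC+q^NF_M\sC$. By Krull's intersection theorem it is a boundary. So $\phi$ is multiplicative on cohomology.
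\end{proof}

\subsection{Independence of the compactification}
We first check the existence statement in the introduction. If $U$ is projective over an affine variety, embed it as a closed subvariety of $\Aff^a\times\PP^b$, with $\mathcal O(1)$ restricting to a multiple of $h$. Resolve its closure in $\PP^a\times\PP^b$ by blowups away from $U$. The hyperplane at infinity pulls back to a nef divisor whose support is the whole boundary. A small perturbation of $\mathcal O(1,1)$ by boundary divisors is ample. This compactification is convex.

We use weak factorisation in the following form~\cite[Theorem 0.3.1]{AKMW}. Two smooth projective simple normal crossings compactifications $X_1,X_2$ of $U$ are joined by a chain of blowups and blowdowns through such compactifications. The centres are smooth and irreducible, lie in the boundary, and have normal crossings with it. Every member of the chain has a projective morphism to $X_1$ or to $X_2$ extending the identity of $U$.

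\begin{proof}[Proof of Theorem~\ref{thm:Z}]
On a fixed compactification, two extensions of $h$ differ by a rational combination of the $D_i$. Lemma~\ref{lem:polarisation} with $t=0$ gives independence of the extension and of the weights.

Join two convex compactifications by a chain as above. Every member is convex. Indeed, the nef divisor pulls back to one with full support, and the pullback of the ample class becomes ample after a small perturbation by exceptional divisors. So it suffices to treat one blowup $\pi\colon X'\to X$ with $X$ convex.

Choose a small rational $\varepsilon>0$ such that $h'=\pi^\star h-\varepsilon E$ is ample. Let $p$ be the correction for $t=0$. The operator $\Theta$ multiplies a sector by $q^{\varepsilon s_E}$, and $s_E>0$ in every term of $p$. So $\Theta p$ is a bulk parameter with no component in sector zero. After tensoring with $\Lambda$ we have
\[
H(\sK_0(X|D,h))\cong H(\sK_p(X'|D',\pi^\star h))\cong H(\sK_{\Theta p}(X'|D',h'))\cong H(\sK_0(X'|D',h')),
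\]
by the filtered form of Theorem~\ref{thm:Y}, Lemma~\ref{lem:polarisation} and Proposition~\ref{prop:gauge} respectively.
\end{proof}

\begin{remark}[Volume forms]
If $U$ has a volume form, the isomorphism can be chosen to preserve cohomological degree. In \S\ref{sec:cone}, give $E$ the coefficient $\lambda_E=\lambda_1+\dots+\lambda_j+c-j$ on $Y_1$, and $-\lambda_E$ on $Y_2$. These choices represent the two logarithmic canonical classes. All the maps above are then homogeneous, provided that we restrict to bulk parameters of degree two. In particular, the naive theta function algebra of a convex pair with $K_X+D$ trivial depends, over $\Lambda$, only on $(U,h)$ and the volume form.
\end{remark}

\section{Examples: the line and the quadric}\label{sec:examples}

\noindent If $D$ is smooth, then $\sK$ is the two-term complex $g\colon\sR\to\sA$. Write $\vartheta=[1]_1$.

\subsection{The affine line}
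For $(\PP^1|\infty)$ we have $r(\vartheta)=x$ and $g(1)=[\pt]_0$. Hence $g(x)=\vartheta\circ[\pt]_0=q^{\deg h}$, and $QH(\Aff^1)=0$.

\subsection{The affine quadric}
Let $X=\PP^1\times\PP^1$ and let $D$ be the diagonal, so that $U$ is diffeomorphic to $T^\star S^2$. Let $q_1,q_2$ be the powers of $q$ attached to the two rulings. They are equal exactly when $h|_U=0$.

Here $K_X+D=-D$. Sector zero of the small model is $H^\star(S^2)$. Each sector $s>0$ is $H^\star(\mathbb{RP}^3)$, placed in degrees $-2s$ and $3-2s$. So the small model has rank one in every degree at most $2$. The odd classes have Koszul degree one and the even classes have Koszul degree zero. The differential therefore maps odd classes to even ones and kills the even ones.

By \eqref{eq:vdim}, only the rulings contribute to $u$, and $r(\vartheta)=x$. With $H$ the point class of $D$ we find
\[
u=(q_1+q_2)x^{-1},\qquad H*H=q_1q_2x^{-2},\qquad \mathsf e=2H+(q_1+q_2)x^{-1}.
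\]
Multiplication by $\mathsf e$ has determinant $(q_1-q_2)^2x^{-2}$.

If $q_1\neq q_2$, then $g$ is injective by Proposition~\ref{prop:restriction}(3). There is no odd cohomology, so over $\Lambda$ every even class is a boundary. Thus $QH(U,h)=0$.

If $q_1=q_2$, then $r$ induces a ring homomorphism $H(\sK)\to\sR/(\mathsf e)$. The target is a ring of series in $q$ and $x$, and $\vartheta$ maps to $x$. So the classes of degree $0,-2,-4,\dots$ survive. Exchanging the factors of $X$ acts by $-1$ in degree $2$ and trivially in degree $1$, so the remaining differential vanishes too. Thus $QH(U,0)$ has rank one in every degree at most $2$, and contains the polynomial ring $\Lambda[\vartheta]$.

These are the ranks of $H_{2-\star}(LS^2)$. The vanishing for $h\neq0$ matches Ritter's vanishing theorem for twisted symplectic cohomology~\cite{Rit}.

\end{document}
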